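\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\co}{co}
\DeclareMathOperator{\dist}{dist}
\newcommand{\cco}{\overline{\operatorname{co}}}
\newcommand{\spann}{\operatorname{span}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Diameter and radius of slices]{Diameter and radius of slices in Banach spaces failing the Radon--Nikod\'ym property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every real Banach space failing the Radon--Nikod\'ym property has an equivalent norm for which all slices of the unit ball have radius $1$, while the infimum of their diameters is any prescribed number in $[1,2]$. The value $1$ extends an example of Rueda Zoca to every space where this is isomorphically possible. The value $2$ proves the conjecture that every space failing the Radon--Nikod\'ym property can be renormed to have the slice diameter two property. We also prove that a Banach space fails the convex point of continuity property (respectively, strong regularity) if and only if it can be renormed to have the diameter two property (respectively, the strong diameter two property). No separability is assumed.
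\end{abstract}

\maketitle

\section{Introduction}

Several isomorphic properties of Banach spaces are governed by the size of certain subsets of convex sets. A Banach space $X$ has the \textit{Radon--Nikod\'ym property (RNP)} exactly when every non-empty closed bounded convex subset of $X$ has slices of arbitrarily small diameter. If slices are replaced by non-empty relatively weakly open subsets we obtain the \textit{convex point of continuity property (CPCP)}, and if they are replaced by convex combinations of slices we obtain \textit{strong regularity}. Each of these properties implies the next one. Their isometric opposites are the \textit{slice diameter two property (slice-D2P)}, the \textit{diameter two property (D2P)} and the \textit{strong diameter two property (SD2P)}, which require all the corresponding subsets of the unit ball to have diameter $2$.

The size of a bounded set $C\subseteq X$ can also be measured by its radius
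$$r(C):=\inf\{t>0: C\subseteq c+tB_X\mbox{ for some }c\in X\}.$$
As in \cite{rz}, we put
$$r(X):=\inf_S r(S),\qquad d(X):=\inf_S\diam(S),$$
where $S$ runs over the slices of $B_X$. Obviously
\begin{equation}\label{eq:trivial}
0\leq r(X)\leq 1\quad\mbox{and}\quad r(X)\leq d(X)\leq 2r(X),
\end{equation}
and both numbers vanish if $X$ has the RNP. The space $X$ has the \textit{r-big slice property (r-BSP)} if $r(X)=1$, and the \textit{r-big weak open property (r-BWOP)} if all non-empty relatively weakly open subsets of $B_X$ have radius $1$.

Ivakhno \cite{ivakhno} asked whether $r(X)=1$ forces $d(X)=2$. A counterexample with $d(X)\leq\sqrt2$ appeared in \cite[Theorem 3.7]{hllnr}. Rueda Zoca \cite[Theorem 1.1]{rz} then reached the extreme case $r(X)=d(X)=1$, with an $\ell_1$-sum of preduals of tree spaces. L\'opez-P\'erez, Mart\'inez Va\~n\'o and Rueda Zoca \cite{lmr} showed that every space containing a complemented copy of $c_0$ can be renormed to have the r-BWOP and $d(X)\leq1+\eps$. Taking an $\ell_1$-sum again, they obtained a space with the r-BWOP and $d(X)=1$.

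For an arbitrary space failing the RNP only approximate results were available. Schachermayer, Sersouri and Werner \cite[Corollary 3.2]{ssw} found equivalent norms with $d(X)\geq 1-\eps$, and Ivakhno \cite[Theorem 2]{ivakhno} found equivalent norms with $r(X)\geq1-\eps$. For Banach lattices one can get $d(X)\geq2-\eps$ \cite{werner}. It has been conjectured that $d(X)=2$ can always be reached (see \cite[p.~553]{bl} and the introduction of \cite{lmr}), and the weaker problem of reaching $r(X)=1$ is Question 1 in the recent paper \cite{lr}.

Our main result says that, up to renorming, the RNP and \eqref{eq:trivial} are the only restrictions on the pair $(r(X),d(X))$.

\begin{theorem}\label{theo:rnp}
Let $X$ be a Banach space failing the RNP, and let $0\leq\rho\leq1$ and $1\leq\theta\leq2$. Then $X$ has an equivalent norm for which
$$r(X)=\rho\quad\mbox{and}\quad d(X)=\theta\rho.$$
In particular, the following are equivalent for every Banach space $X$:
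\begin{enumerate}
\item $X$ fails the RNP.
\item $X$ has an equivalent norm for which $r(X)=d(X)=1$.
\item $X$ has an equivalent norm with the slice-D2P.
\end{enumerate}
\end{theorem}

The corresponding result for weakly open sets is also true.

\begin{theorem}\label{theo:cpcp}
Let $X$ be a Banach space failing the CPCP, and let $0\leq\rho\leq1$ and $1\leq\theta\leq2$. Then $X$ has an equivalent norm for which $r(X)=\rho$, $d(X)=\theta\rho$, and every non-empty relatively weakly open subset of the unit ball has radius at least $\rho$ and diameter at least $\theta\rho$.

In particular, a Banach space fails the CPCP if and only if it has an equivalent norm with the D2P, and if and only if it has an equivalent norm with the r-BWOP and $d(X)=1$.
\end{theorem}

This answers \cite[Question 2]{lr}. A D2P renorming was known for spaces containing $c_0$ \cite{blr1,blr2}. For convex combinations of slices we get the following theorem, which Langemets and L\'opez-P\'erez \cite{ll} had proved, with a dual norm, for duals of separable spaces.

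\begin{theorem}\label{theo:sr}
A Banach space fails to be strongly regular if and only if it has an equivalent norm with the SD2P.
\end{theorem}

As a consequence, there is a space with the point of continuity property and the slice-D2P, and there is a strongly regular space with the D2P (Corollary \ref{coro:examples}). This settles questions from \cite{blr1}, \cite{rz} and \cite{lr}.

All three proofs rest on the construction of a bounded convex set $Q$ and a continuous seminorm $p$ with the following feature: a point $y$ with $p(y)<1$ can be moved along differences of elements of $Q$, by steps of $p$-length almost $1$, without leaving the unit ball of $p$. The seminorm is the supremum of countably many functionals, and the step is chosen according to $y$. This is why a single countable construction works in non-separable spaces. Section \ref{section:prelim} contains two elementary estimates. In Section \ref{section:cpcp} we treat spaces failing the CPCP, and prove Theorems \ref{theo:cpcp} and \ref{theo:sr}. In Section \ref{section:sr} we treat strongly regular spaces, where small convex combinations of slices are used to localise the functionals, and we complete the proof of Theorem \ref{theo:rnp}.

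Some of the ingredients are borrowed. The set $Q$ of Section \ref{section:cpcp} is modelled on a subset of $c_0$ due to Argyros, Odell and Rosenthal \cite{aor}. The idea of placing a translate of such a set at the top of the unit ball comes from \cite{blr1,blr2,lmr}. We also use Blackwell's approachability argument \cite{blackwell}, Kaplansky's compactness argument for the countable tightness of the weak topology, and approximate bushes (see \cite{kr}). Operators from $L_1$ and small combinations of slices were used together by Schachermayer \cite{scha} in his work on the Krein--Milman property.

\bigskip

\textbf{Terminology:} All Banach spaces are real, $B_X$ is the closed unit ball of $X$, and $X$ is regarded as a subspace of $X^{**}$. For a subspace $E$ of $X^{**}$ we write $E_\perp:=\{g\in X^*: z(g)=0\mbox{ for all }z\in E\}$. The convex hull and the closed convex hull are denoted by $\co$ and $\cco$. \textit{Convex coefficients} are finitely many non-negative numbers adding up to $1$.

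A \textit{slice} of a bounded set $C$ is a non-empty set of the form $\{x\in C: f(x)>\alpha\}$, with $f\in X^*$ and $\alpha\in\mathbb R$. We will use Bourgain's lemma \cite[Lemma II.1]{ggms}: every non-empty relatively weakly open subset of a closed bounded convex set $C$ contains a convex combination of slices of $C$.

The original norm is always $\Vert\cdot\Vert$, with unit ball $B_X$, and a new norm is denoted by $\vert\cdot\vert$. From now on $\rho\in[0,1]$ and $\theta\in[1,2]$ are fixed, and
$$\beta:=\theta-1\in[0,1].$$

\section{Preliminary estimates}\label{section:prelim}

The first lemma is a version of the usual argument for selecting basic sequences.

\begin{lemma}\label{lemma:perp}
Let $E\subseteq X^{**}$ be a finite-dimensional subspace and let $\delta>0$. There is a weak neighbourhood $V$ of $0$ in $X$ such that, for every $w\in V$ with $\Vert w\Vert>\delta$, some $g\in B_{X^*}\cap E_\perp$ satisfies $g(w)>\delta/4$.
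\end{lemma}

\begin{proof}
Take a finite set $\Phi\subseteq B_{X^*}$ with $\Vert z\Vert\leq2\max_{\phi\in\Phi}\vert z(\phi)\vert$ for all $z\in E$, and let $V:=\{w:\vert\phi(w)\vert<\delta/8\mbox{ for all }\phi\in\Phi\}$. If $w\in V$ and $z\in E$, then $\Vert z\Vert\leq2\Vert w-z\Vert+\delta/4$, so $\Vert w\Vert\leq3\Vert w-z\Vert+\delta/4$. Thus $\Vert w\Vert>\delta$ gives $\dist(w,E)>\delta/4$. Since $E$ is weak$^*$ closed, $(E_\perp)^*=X^{**}/E$, and the result follows.
\end{proof}

The second lemma will supply the upper bounds for $r(X)$ and $d(X)$.

\begin{lemma}\label{lemma:upper}
Let $Q\subseteq B_X$ be non-empty and convex, and let $e\in X$ with $\Vert e\Vert=6$. Suppose that the closed unit ball $B$ of an equivalent norm $\vert\cdot\vert$ satisfies
$$Q\cup\tfrac1\theta(Q-Q)\cup(e+\rho Q)\subseteq B\subseteq\cco\big(4B_X\cup(e+\rho Q)\cup-(e+\rho Q)\big).$$
Then $r(X,\vert\cdot\vert)\leq\rho$ and $d(X,\vert\cdot\vert)\leq\theta\rho$.
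\end{lemma}

\begin{proof}
Choose $f\in B_{X^*}$ with $f(e)=6$, and put $a:=\sup f(e+\rho Q)\geq5$. On $D:=\co(4B_X\cup-(e+\rho Q))$ we have $f\leq4\leq a-1$. Hence $\sup f(B)=a$.

Let $\alpha>0$. Suppose that $y=(1-\lambda)z+\lambda z'$, with $z\in e+\rho Q$, $z'\in D$ and $\lambda\in[0,1]$, satisfies $f(y)>a-\alpha$. Then $\lambda<\alpha$, so $\Vert y-z\Vert\leq14\alpha$. By density,
$$\{y\in B:f(y)>a-\alpha\}\subseteq e+\rho Q+15\alpha B_X.$$
The set $e+\rho Q$ is contained in $e+\rho B$ and has $\vert\cdot\vert$-diameter at most $\theta\rho$. It remains to let $\alpha\to0$.
\end{proof}

\section{Renormings of spaces failing the CPCP}\label{section:cpcp}

In this section we prove Theorems \ref{theo:cpcp} and \ref{theo:sr} by a common construction. We fix $\kappa\in\{1,\infty\}$, $0<\delta<1$ and a closed convex set $K$ with $0\in K\subseteq B_X$, and we assume that
\begin{equation}\label{eq:standing}
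\begin{gathered}
\mbox{for every integer $1\leq k\leq\kappa$, every convex combination of $k$ non-empty}\\
\mbox{relatively weakly open subsets of $K$ has diameter greater than $2\delta$.}
\end{gathered}
\end{equation}
If $X$ fails the CPCP then, after a translation and a dilation, such $K$ and $\delta$ exist with $\kappa=1$. If $X$ is not strongly regular they exist with $\kappa=\infty$, by Bourgain's lemma. Put
$$M:=\frac8\delta,\qquad\eta:=\frac1{2M}.$$
Throughout the section $k$ is a positive integer with $k\leq\kappa$.

\begin{lemma}\label{lemma:onestep}
Let $q_1,\ldots,q_k\in K$, let $E\subseteq X^{**}$ be a finite-dimensional subspace and let $V$ be a weak neighbourhood of $0$ in $X$. There are $w_i\in V\cap(K-q_i)$ and $g\in E_\perp$ such that $\Vert g\Vert\leq M$ and $g(w_i)=1$ for $1\leq i\leq k$.
\end{lemma}

\begin{proof}
Put $\nu:=\delta/4$. We first observe that, for any data as in the statement and any convex coefficients $\lambda_1,\ldots,\lambda_k$, there are $w_i\in V\cap(K-q_i)$ and $g\in B_{X^*}\cap E_\perp$ with
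\begin{equation}\label{eq:average}
\sum_{i=1}^k\lambda_ig(w_i)>\nu.
\end{equation}
Indeed, we may assume that $V$ is weakly open, absolutely convex and as in Lemma \ref{lemma:perp}. By \eqref{eq:standing}, the subset $\sum_i\lambda_i(V\cap(K-q_i))$ of $V$ has an element of norm greater than $\delta$, and Lemma \ref{lemma:perp} applies to this element.

To pass from an average to all the indices we argue as in \cite{blackwell}. Assume that $V$ is absolutely convex, and fix an integer $J\geq144k/\nu^2$. For $j=1,\ldots,J$ we choose vectors $w_1^j,\ldots,w_k^j$ and a functional $g_j$. We write
$$D_j:=\Big(\sum_{l\leq j}\big(\nu-g_l(w_i^l)\big)\Big)_{i=1}^k\in\mathbb R^k,\qquad D_0:=0,$$
and $D_j^+$ for the coordinatewise positive part of $D_j$. At step $j$ we apply \eqref{eq:average} to
\begin{itemize}
\item the points $q_i+\sum_{l<j}w_i^l\in K$;
\item the span of $E$ and all the $w_i^l$ with $l<j$;
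\item the neighbourhood $\{w\in J^{-1}V:\vert g_l(w)\vert<\nu/(4J)\mbox{ for }l<j\}$;
\item convex coefficients proportional to $D_{j-1}^+$ (arbitrary if $D_{j-1}^+=0$).
\end{itemize}
The vector $\Delta:=D_j-D_{j-1}$ then satisfies $\langle D_{j-1}^+,\Delta\rangle\leq0$ and $\Vert\Delta\Vert_\infty\leq3$. Therefore
$$\Vert D_j^+\Vert_2^2\leq\Vert D_{j-1}^++\Delta\Vert_2^2\leq\Vert D_{j-1}^+\Vert_2^2+9k.$$
So every coordinate of $D_J$ is at most $3\sqrt{kJ}\leq J\nu/4$, that is, $\frac1J\sum_jg_j(w_i^j)\geq3\nu/4$ for every $i$.

Put $w_i:=\sum_jw_i^j\in V\cap(K-q_i)$ and $g:=\frac1J\sum_lg_l\in B_{X^*}\cap E_\perp$. We have $g_l(w_i^j)=0$ for $l>j$ and $\vert g_l(w_i^j)\vert<\nu/(4J)$ for $l<j$. Hence $g(w_i)\geq\nu/2$. Since $V\cap(K-q_i)$ is convex and contains $0$, we can shrink each $w_i$ so that $g(w_i)=\nu/2$. Finally, replace $g$ by $2g/\nu$.
\end{proof}

The next lemma is the key step. We need finitely many moves and functionals such that, whatever $y$ is, one of the moves keeps \emph{all} the functionals essentially bounded by $1$. We obtain them by averaging along the branches of a tall finite tree. Set
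$$a_i:=1\quad(1\leq i\leq k),\qquad a_i:=-\beta\quad(k<i\leq2k).$$

\begin{lemma}\label{lemma:block}
Let $q_1,\ldots,q_{2k}\in K$, let $E\subseteq X$ be a finite-dimensional subspace, let $\Phi\subseteq X^*$ be finite, and let $m\in\mathbb N$ and $\eps>0$. There are a non-empty finite set $\Gamma$, vectors $w_i^b\in K-q_i$ and functionals $h_b\in E_\perp$ with $\Vert h_b\Vert\leq2M$ $(b\in\Gamma$, $1\leq i\leq2k)$ such that:
\begin{enumerate}
\item $\vert\phi(w_i^b)\vert\leq\eps$ for all $\phi\in\Phi$, $b$ and $i$.
\item $\vert h_b(w_i^b)-a_i\vert\leq\eps$ and $-\beta-\eps\leq h_{b'}(w_i^b)\leq1+\eps$ for all $b$, $b'$ and $i$.
\item Given $F\subseteq mB_X$ and $\Psi\subseteq mB_{X^*}$ with at most $m$ elements each, there is $b\in\Gamma$ such that, for all $i$,
$$\vert h_b(y)\vert\leq\eps\quad(y\in F),\qquad\vert\psi(w_i^b)\vert\leq\eps\quad(\psi\in\Psi),$$
$$\vert h_{b'}(y+w_i^b)\vert\leq1+2\eps\quad\big(b'\in\Gamma,\ y\in F\cap(E+\eta B_X)\big).$$
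\end{enumerate}
\end{lemma}

\begin{proof}
Fix an integer $J\geq8M/\eps$ and put $\gamma:=\eps/(2J)$. We will use the following consequence of Lemma \ref{lemma:onestep}. Given $z_1,\ldots,z_{2k}\in K$, a finite-dimensional subspace $E'\subseteq X^{**}$ and a weak neighbourhood $V$ of $0$, there are $u_i\in V$ and $f\in E'_\perp$ with
\begin{equation}\label{eq:twosided}
z_i+u_i\in K,\qquad\Vert f\Vert\leq2M,\qquad\vert f(u_i)-a_i\vert\leq\gamma\qquad(1\leq i\leq2k).
\end{equation}
To see this, apply Lemma \ref{lemma:onestep} to $z_1,\ldots,z_k$ to get $u_1,\ldots,u_k$ and $g$. Then apply it to $z_{k+1},\ldots,z_{2k}$, the span of $E'\cup\{u_1,\ldots,u_k\}$ and $V\cap\{\vert g\vert<\gamma\}$ to get $u_{k+1},\ldots,u_{2k}$ and $g'$. The functional $f:=g-\beta g'$ works.

We now build a finite rooted tree whose leaves all have height $J$. Each node $s$ other than the root will carry vectors $u_1^s,\ldots,u_{2k}^s$ and a functional $f_s$. Sums over $s\leq t$ omit the root, and we will have $z_i^t:=q_i+\sum_{s\leq t}u_i^s\in K$ for every node $t$.

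The nodes of height less than $J$ are processed one at a time. When $t$ is processed, let $E_t$ be the span of $E$ and all the vectors constructed so far, and let $\Phi_t$ consist of $\Phi$ and all the functionals constructed so far. Consider the set
$$\Omega:=(mB_{X^{**}})^m\times(mB_{X^*})^m,$$
which is compact for the product of the weak$^*$ topologies. For each $((\xi_l),(\psi_l))\in\Omega$ there are $u_1,\ldots,u_{2k}$ and $f\in(E_t)_\perp$ which satisfy \eqref{eq:twosided} for the points $z_i^t$, satisfy $\vert\phi(u_i)\vert\leq\gamma$ for $\phi\in\Phi_t$, and satisfy
\begin{equation}\label{eq:good}
\vert\xi_l(f)\vert<\gamma,\qquad\vert\psi_l(u_i)\vert<\gamma\qquad(1\leq l\leq m,\ 1\leq i\leq2k).
\end{equation}
For fixed $(u_i)$ and $f$, condition \eqref{eq:good} defines an open subset of $\Omega$. So finitely many of these choices suffice for all the points of $\Omega$, and we attach them to $t$ as its immediate successors. The process stops after finitely many steps.

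If $s$ and $s'$ have different immediate predecessors, then $\vert f_{s'}(u_i^s)\vert\leq\gamma$; this follows from the definition of $E_t$ if $s'$ was created after $s$, and from that of $\Phi_t$ otherwise. In any case $\vert f_{s'}(u_i^s)\vert\leq4M$.

Let $\Gamma$ be the set of leaves and, for $b\in\Gamma$, define
$$w_i^b:=\sum_{s\leq b}u_i^s,\qquad h_b:=\frac1J\sum_{s\leq b}f_s.$$
Then (1) is clear. Given $b,b'\in\Gamma$, let $\tau J$ be the number of nodes other than the root which lie on both branches, so that $\tau\in[0,1]$. Among the $J^2$ pairs $(s,s')$ with $s\leq b$ and $s'\leq b'$, exactly $\tau J$ have $s=s'$, and at most one consists of distinct nodes with the same immediate predecessor. Consequently
\begin{equation}\label{eq:tau}
\vert h_{b'}(w_i^b)-\tau a_i\vert\leq\frac{J^2\gamma+4M}{J}\leq\eps,
\end{equation}
which gives (2).

To prove (3), start at the root and move at each step to a successor that satisfies \eqref{eq:good} for $F$ and $\Psi$. We arrive at a leaf $b$ such that $\vert f_s(y)\vert<\gamma$ and $\vert\psi(u_i^s)\vert<\gamma$ for all $s\leq b$, $y\in F$ and $\psi\in\Psi$. This yields the first two inequalities. Now let $y\in F\cap(E+\eta B_X)$ and $b'\in\Gamma$. Every $f_s$ vanishes on $E$, so $\vert f_s(y)\vert\leq2M\eta=1$. Separating the nodes common to both branches from the others, we get $\vert h_{b'}(y)\vert\leq\gamma+1-\tau$. Together with \eqref{eq:tau}, this gives
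\[\vert h_{b'}(y+w_i^b)\vert\leq(\gamma+1-\tau)+(\tau+\eps)\leq1+2\eps.\qedhere\]
\end{proof}

Iterating this lemma produces the set and the seminorm announced in the introduction.

\begin{proposition}\label{prop:weak}
Let $e\in X$. There are a convex set $Q$ with $0\in Q\subseteq K$ and a continuous seminorm $p$ on $X$ with the following properties.
\begin{enumerate}
\item $p(e)=0$, $p\leq1$ on $Q$, and $p\leq\theta$ on $Q-Q$.
\item Let $k\leq\kappa$, let $q_1,\ldots,q_k\in Q$, and let $y_1,\ldots,y_k\in\spann(Q\cup\{e\})+\eta B_X$ satisfy $p(y_i)<1$. Let $c\in X$, let $\eps>0$ and let $V$ be a weak neighbourhood of $0$. Then there are $u_i,v_i\in V\cap(Q-q_i)$ and $h\in X^*$ with $\vert h\vert\leq p$ such that, for $1\leq i\leq k$,
$$p(y_i+u_i)<1,\qquad p(y_i+v_i)<1,$$
$$h(u_i)>1-\eps,\qquad h(u_i-v_i)>\theta-\eps,\qquad\vert h(y_i-c)\vert<\eps.$$
\end{enumerate}
\end{proposition}

\begin{proof}
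Let $\eps_n:=2^{-n}$. We construct finite sets $\{0\}=P_0\subseteq P_1\subseteq\cdots\subseteq K$ and finite sets $G_n\subseteq2MB_{X^*}$. At step $n\geq1$ we select a tuple $(q_1,\ldots,q_k)$, with $k\leq\kappa$, of rational convex combinations of elements of $P_{n-1}$. Only countably many tuples ever become available, so we can arrange that each of them is selected infinitely often. Put $q_{k+i}:=q_i$ and apply Lemma \ref{lemma:block} with
$$E=E_n:=\spann(P_{n-1}\cup\{e\}),\quad\Phi=\bigcup_{j<n}G_j,\quad m=n,\quad\eps=\eps_n.$$
Let $G_n:=\{h_b:b\in\Gamma\}$, and let $P_n$ consist of $P_{n-1}$ and all the points $q_i+w_i^b$. Finally, define
$$Q:=\co\Big(\bigcup_nP_n\Big),\qquad p_n(x):=\frac{\max_{h\in G_n}\vert h(x)\vert}{1+4\eps_n},\qquad p:=\sup_np_n\leq2M\Vert\cdot\Vert.$$

A functional $h\in G_n$ vanishes at $e$ and on $P_{n-1}$, so it maps $P_n$ into $[-\beta-\eps_n,1+\eps_n]$ by Lemma \ref{lemma:block}(2). By Lemma \ref{lemma:block}(1), each later step $j$ moves the ends of this interval by at most $\eps_j$. Hence $h(Q)\subseteq[-\beta-2\eps_n,1+2\eps_n]$, and (1) follows.

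We prove (2) first when the $q_i$ are rational convex combinations of elements of $\bigcup_nP_n$. Take a finite set $\Psi\subseteq B_{X^*}$ such that $w\in V$ whenever $\max_{\psi\in\Psi}\vert\psi(w)\vert$ is small enough, and put $F:=\{y_1,\ldots,y_k,c\}$. Let $n$ be a step at which $(q_1,\ldots,q_k)$ is selected. We take $n$ so large that Lemma \ref{lemma:block}(3) applies to $F$ and $\Psi$, that $y_i\in E_n+\eta B_X$, and that $p(y_i)+\eps_n<1$ for all $i$. With the resulting $b$, set
$$u_i:=w_i^b,\qquad v_i:=w_{k+i}^b,\qquad h:=\frac{h_b}{1+4\eps_n}.$$
Then $u_i,v_i\in Q-q_i$ and $\vert h\vert\leq p$. If $n$ is large enough, then $u_i,v_i\in V$ and the three inequalities involving $h$ hold. Moreover, for $w\in\{u_i,v_i\}$,
$$p_j(y_i+w)\leq\begin{cases}p(y_i)+\eps_n&\mbox{if $j<n$, by Lemma \ref{lemma:block}(1),}\\ (1+2\eps_n)/(1+4\eps_n)&\mbox{if $j=n$, by Lemma \ref{lemma:block}(3),}\\ p(y_i)&\mbox{if $j>n$, because $w\in E_j$.}\end{cases}$$
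Thus $p(y_i+w)<1$.

In the general case we may assume that $V$ is convex. Given $0<\lambda<1$, approximating the coefficients of $q_i$ by rational ones allows us to write $q_i=\lambda q_i'+(1-\lambda)q_i''$, where $q_i'$ is a rational convex combination as above and $q_i''\in Q$. Apply the first case to the points $q_i'$ with $\eps/2$. If $\lambda$ is close enough to $1$, the vectors $\lambda u_i$ and $\lambda v_i$ satisfy all the requirements, by convexity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:cpcp}]
Take $\kappa=1$ and $e\in X$ with $\Vert e\Vert=6$, and let $Q$ and $p$ be given by Proposition \ref{prop:weak}. Define
$$Z:=\eta B_X+Q-Q\subseteq3B_X,\qquad H:=\co\big(Z\cup(e+\rho Q)\cup-(e+\rho Q)\big),$$
and let $B$ be the closure of $\{y\in H:p(y)<1\}$. This set is bounded, absolutely convex and has non-empty interior, so it is the unit ball of an equivalent norm $\vert\cdot\vert$, and $p\leq\vert\cdot\vert$. Since $H$ is absolutely convex, $B$ contains $\{y\in H:p(y)\leq1\}$. By Proposition \ref{prop:weak}(1) it therefore contains $Q$, $\frac1\theta(Q-Q)$ and $e+\rho Q$. Lemma \ref{lemma:upper} gives $r(X,\vert\cdot\vert)\leq\rho$ and $d(X,\vert\cdot\vert)\leq\theta\rho$.

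Let $W$ be a non-empty relatively weakly open subset of $B$, and choose $y\in W\cap H$ with $p(y)<1$. Write
$$y=\lambda_1(e+\rho q_1)-\lambda_2(e+\rho q_2)+\lambda_3z,$$
with convex coefficients $\lambda_1,\lambda_2,\lambda_3$, $q_1,q_2\in Q$ and $z\in Z$. Replacing $W$ by $-W$ if necessary, we may assume that $\lambda:=\lambda_1-\lambda_2\geq0$. As in \cite[Lemma 2.4]{blr2}, the fact that $\frac\rho2(q_1-q_2)\in Z$ lets us rewrite $y$ as
$$y=\lambda(e+\rho q_1)+(1-\lambda)(x+q_3-q_4),\qquad x\in\eta B_X,\quad q_3,q_4\in Q.$$
Put $y_0:=\lambda e+(1-\lambda)(x-q_4)$ and $\sigma:=\lambda\rho+1-\lambda\geq\rho$. Since $Q$ is convex, $y\in y_0+\sigma Q\subseteq H$. So there is $q\in Q$ with $y+\sigma(Q-q)\subseteq H$, and in particular
$$y+\rho(Q-q)\subseteq H.$$

Take a convex weak neighbourhood $V$ of $0$ with $(y+V)\cap B\subseteq W$. Given $c\in X$ and $\eps>0$, apply Proposition \ref{prop:weak}(2) to $q$ and $y$ to obtain $u$, $v$ and $h$. The points $y+\rho u$ and $y+\rho v$ belong to $H\cap(y+V)$ and, by convexity, to $\{p<1\}$. Hence they lie in $W$. Furthermore,
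$$\vert\rho u-\rho v\vert\geq\rho\,h(u-v)\geq\rho(\theta-\eps),\qquad\vert y+\rho u-c\vert\geq h(y-c)+\rho\,h(u)\geq\rho(1-\eps)-\eps.$$
So $W$ has diameter at least $\theta\rho$ and radius at least $\rho$. This applies in particular to slices, which proves the first assertion.

The last assertion follows by taking $\rho=1$ and $\theta\in\{1,2\}$. The converse implications hold because, in a space with the CPCP, every equivalent unit ball has non-empty relatively weakly open subsets of arbitrarily small diameter.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:sr}]
A strongly regular space has no equivalent norm with the SD2P, by definition. Suppose that $X$ is not strongly regular, and apply Proposition \ref{prop:weak} with $\kappa=\infty$, $\theta=2$ and $e=0$. Let $Z:=\eta B_X+Q-Q$. The closure $B$ of $\{y\in Z:p(y)<1\}$ is the unit ball of an equivalent norm $\vert\cdot\vert\geq p$.

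Let $\sum_{i=1}^k\lambda_iS_i$ be a convex combination of slices of $B$. Choose $y_i\in S_i\cap Z$ with $p(y_i)<1$, and a weak neighbourhood $V$ of $0$ with $(y_i+V)\cap B\subseteq S_i$ for all $i$. By the definition of $Z$ there are $q_i\in Q$ with $y_i+Q-q_i\subseteq Z$. Given $\eps>0$, Proposition \ref{prop:weak}(2) provides $u_i$, $v_i$ and $h$ such that $y_i+u_i,\,y_i+v_i\in S_i$ and
$$\Big\vert\sum_{i=1}^k\lambda_i(y_i+u_i)-\sum_{i=1}^k\lambda_i(y_i+v_i)\Big\vert\geq\sum_{i=1}^k\lambda_ih(u_i-v_i)>2-\eps.$$
Hence $\sum_i\lambda_iS_i$ has diameter $2$.
\end{proof}

\section{Renormings of strongly regular spaces}\label{section:sr}

A space which is not strongly regular fails the CPCP, so Theorem \ref{theo:cpcp} reduces Theorem \ref{theo:rnp} to the strongly regular case. Until the proof of that theorem, $X$ is a strongly regular Banach space failing the RNP. We begin with a standard reformulation of the failure of the RNP.

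\begin{lemma}\label{lemma:family}
There are $\delta>0$ and a non-empty family $\mathcal K$ of convex subsets of $B_X$, all of diameter greater than $\delta$, such that every slice of a member of $\mathcal K$ contains a member of $\mathcal K$.
\end{lemma}

\begin{proof}
By \cite[Theorem III.1.5]{du}, there are a probability measure $\mu$ and a norm-one operator $T:L_1(\mu)\longrightarrow X$ which is not representable, that is, not of the form $Tu=\int u\varphi\,d\mu$ with $\varphi\in L_\infty(\mu,X)$. For a set $A$ of positive measure let
$$K_A:=\co\{T(\chi_{A'})/\mu(A'):A'\subseteq A,\ \mu(A')>0\}\subseteq B_X.$$
A slice $\{x\in K_A:f(x)>\alpha\}$ contains $K_{A'}$, where $A':=A\cap\{T^*f>\alpha\}$ has positive measure. So it suffices to find $\delta>0$ and $A_0$ of positive measure such that $\diam(K_A)>\delta$ for all $A\subseteq A_0$ of positive measure.

Suppose that this is impossible. By exhaustion, for every $\delta>0$ the measure space splits, up to a null set, into countably many sets $A_j$ with $\diam(K_{A_j})\leq\delta$. If $z_j\in K_{A_j}$, then $\sum_jz_j\chi_{A_j}$ represents an operator at distance at most $\delta$ from $T$. The representable operators form a subspace isometric to $L_\infty(\mu,X)$, hence a closed one. So $T$ is representable, a contradiction.
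\end{proof}

Fix such $\delta$ and $\mathcal K$, and put $M:=8/\delta$. For every $C\in\mathcal K$ and $\eps>0$ we have:
\begin{enumerate}
\item[(K1)] Given finitely many functionals, $C$ contains a member of $\mathcal K$ on which each of them has oscillation at most $\eps$.
\item[(K2)] There are $C_1,\ldots,C_m\in\mathcal K$ contained in $C$ and convex coefficients $\lambda_1,\ldots,\lambda_m$ with $\diam(\sum_l\lambda_lC_l)\leq\eps$.
\end{enumerate}
Property (K1) is obtained by slicing once for each functional. Property (K2) follows from strong regularity applied to $\overline C$, since every slice of $\overline C$ contains a slice of $C$. These two properties give localised functionals.

\begin{lemma}\label{lemma:local}
Let $C,C_1,\ldots,C_N\in\mathcal K$, not necessarily distinct, let $E\subseteq X$ be a finite-dimensional subspace and let $\eps>0$. There are $g\in E_\perp$ with $\Vert g\Vert\leq M$ and members $C'\subseteq C$, $C_i'\subseteq C_i$ of $\mathcal K$ such that $\vert g-1\vert\leq\eps$ on $C'$ and $\vert g\vert\leq\eps$ on every $C_i'$.
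\end{lemma}

\begin{proof}
By (K2), for each $i$ there are members $C_{i,l}\subseteq C_i$ of $\mathcal K$ and convex coefficients $\lambda_{i,l}$ with $\diam(\sum_l\lambda_{i,l}C_{i,l})\leq\eps/M$. Enlarge $E$ so that it meets every $C_{i,l}$, and let $V$ be given by Lemma \ref{lemma:perp} for $E$ and $\delta$. By (K1) there are $x,x'\in C$ with $x-x'\in V$ and $\Vert x-x'\Vert>\delta$. So some $g_0\in B_{X^*}\cap E_\perp$ satisfies $g_0(x-x')>\delta/4$. After a change of sign if necessary, $a:=\sup g_0(C)>\delta/8$. Put $g:=g_0/a$, and take $C'\in\mathcal K$ inside the slice $\{z\in C:g(z)>1-\eps\}$.

Fix $i$. The oscillation of $g$ on $\sum_l\lambda_{i,l}C_{i,l}$ is at most $\eps$, and it equals the corresponding average of the oscillations of $g$ on the sets $C_{i,l}$. Hence $g$ has oscillation at most $\eps$ on one of these sets, which we call $C_i'$. Since $g$ vanishes at a point of $C_i'$, we get $\vert g\vert\leq\eps$ on $C_i'$.
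\end{proof}

The next result plays the role of Proposition \ref{prop:weak}. Again $\eps_j:=2^{-j}$.

\begin{proposition}\label{prop:bush}
Let $e\in X$. There are a sequence $(x_j)_{j\geq0}$ in $B_X$ and a continuous seminorm $p$ on $X$ with the following properties.
\begin{enumerate}
\item $p(e)=0$, and $p(x_j)\leq1$ and $p(x_j-x_l)\leq\theta$ for all $j,l$.
\item Let $j\geq0$ and $y,c\in X$ with $p(y)\leq1$, and write $y_l:=y+x_l-x_j$. There are convex coefficients $\lambda_1,\ldots,\lambda_m$ and indices $s_i,t_i>j$ such that
\begin{enumerate}
\item $\Vert y-\sum_i\lambda_iy_{n_i}\Vert\leq\eps_j$ for every choice of $n_i\in\{s_i,t_i\}$;
\item $p(y_{s_i})\leq1+2\eps_j$ and $p(y_{t_i})\leq1+2\eps_j$ for all $i$;
\item $p(y_{s_i}-y_{t_i})\geq\theta-\eps_j$ and $p(y_{s_i}-c)\geq1-\eps_j$ for all $i$.
\end{enumerate}
\end{enumerate}
\end{proposition}

\begin{proof}
We construct inductively sets $D_n\in\mathcal K$ and points $x_n\in D_n$ for $n\geq0$, and functionals $g_n$ for $n\geq1$. Step $n$ always ends in the following way. Once $D_n$ has been chosen, (K2) gives members $C_{n,1},\ldots,C_{n,m_n}$ of $\mathcal K$ inside $D_n$ and convex coefficients $\lambda_{n,i}$ with
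$$\diam\Big(\sum_i\lambda_{n,i}C_{n,i}\Big)\leq\eps_n.$$
We pick $x_n\in\sum_i\lambda_{n,i}C_{n,i}\subseteq D_n$. The pairs $(n,i)$ are called \textit{slots}. Each slot has a \textit{current set} in $\mathcal K$, which is initially $C_{n,i}$ and decreases at later steps.

At step $0$, let $D_0$ be any member of $\mathcal K$. At step $n\geq1$, select a slot $\sigma(n)=(j,i)$ with $j<n$, in such a way that every slot is selected infinitely often in the course of the construction. We call $j$ the \textit{parent} of $n$. Apply Lemma \ref{lemma:local} with $\eps_n$ and $E=\spann\{e,x_0,\ldots,x_{n-1}\}$, where $C$ is the current set of $\sigma(n)$ and $C_1,\ldots,C_N$ are the current sets of all existing slots, including $\sigma(n)$. Call the resulting functional $g_n$. Replace each current set by the corresponding subset on which $\vert g_n\vert\leq\eps_n$. By (K1), choose $D_n\in\mathcal K$ inside $C'$ on which each of $g_1,\ldots,g_n$ has oscillation at most $\eps_n$. Then end the step as described above.

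The construction has the following properties.
\begin{enumerate}
\item[(i)] $g_n(e)=0$, $g_n(x_l)=0$ for $l<n$, and $\vert g_n(x_n)-1\vert\leq\eps_n$.
\item[(ii)] $-\eps_n\leq g_n(x_l)\leq1+\eps_n$ for all $l$. If $l>n$ and the parent of $l$ is smaller than $n$, then $\vert g_n(x_l)\vert\leq\eps_n$.
\item[(iii)] If $j$ is the parent of $l$ and $n\neq l$, then $\vert g_n(x_l-x_j)\vert\leq\eps_j$.
\item[(iv)] If $\sigma(n_i)=(j,i)$ for $1\leq i\leq m_j$, then $\Vert x_j-\sum_i\lambda_{j,i}x_{n_i}\Vert\leq\eps_j$.
\end{enumerate}
Property (i) is immediate. For (ii), note that at the end of step $n$ we have $\vert g_n\vert\leq\eps_n$ on the current sets of the old slots and $\vert g_n-1\vert\leq\eps_n$ on those of the new slots. Everything chosen later lies inside one of these sets, and inside the current set of $\sigma(l)$ in the case of $x_l$ when this slot already exists. In (iii), the case $n\leq j$ holds because $x_l,x_j\in D_j$, and the case $n>j$ follows from (i) and (ii). Finally, (iv) holds because $x_{n_i}\in C_{j,i}$.

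For each slot $\omega$, split the infinite set $\{n:\sigma(n)=\omega\}$ into consecutive pairs $(s,t)$ with $s<t$. Let $f_\omega$ be a weak$^*$ cluster point of the bounded sequence $(g_s-\beta g_t)$ indexed by these pairs. By (i), $f_\omega$ vanishes at $e$ and at every $x_l$. Put
$$h_{s,t}:=g_s-\beta g_t-f_\omega.$$
Then $\Vert h_{s,t}\Vert\leq4M$, and $0$ is a weak$^*$ cluster point of the sequence $(h_{s,t})$ associated with any one slot. Define
$$p(x):=\sup_{(s,t)}\frac{\vert h_{s,t}(x)\vert}{1+4\eps_s},$$
where the supremum runs over the pairs of all the slots. By (ii), $h_{s,t}(x_l)\in[-\beta-2\eps_s,1+2\eps_s]$ for every $l$. Together with (i), this gives (1).

To prove (2), take $\lambda_i:=\lambda_{j,i}$. For each $i$ choose a pair $(s,t)=(s_i,t_i)$ of the slot $(j,i)$ for which $\eps_s$, $\vert h_{s,t}(y)\vert$ and $\vert h_{s,t}(c)\vert$ are all at most $\eps_j/20$. Then (a) is (iv). By (i) and (ii),
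$$h_{s,t}(x_j)=0,\qquad\vert h_{s,t}(x_s)-1\vert\leq\eps_s,\qquad\vert h_{s,t}(x_t)+\beta\vert\leq2\eps_s.$$
This gives (c), and also $\vert h_{s,t}(y_l)\vert/(1+4\eps_s)\leq1+\eps_j$ for $l\in\{s,t\}$. Any other pair $(s',t')$ is disjoint from $\{s,t\}$, so (iii) yields $\vert h_{s',t'}(y_l-y)\vert\leq2\eps_j$ for $l\in\{s,t\}$. Since $p(y)\leq1$, we obtain (b).
\end{proof}

The errors in Proposition \ref{prop:bush} are removed by the usual limiting argument for approximate bushes.

\begin{lemma}\label{lemma:limit}
Let $p$ be a continuous seminorm, let $A_0\supseteq A_1\supseteq\cdots$ be non-empty bounded subsets of $X$, and let $(\gamma_n)$ be a summable sequence of positive numbers. Suppose that for all $n$, $y\in A_n$ and $c\in X$ there are convex coefficients $\lambda_i$ and points $u_i,v_i\in A_{n+1}$ such that
$$p(u_i-v_i)\geq\theta-\gamma_n,\qquad p(u_i-c)\geq1-\gamma_n,\qquad\Big\Vert y-\sum_i\lambda_iz_i\Big\Vert\leq\gamma_n$$
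for every choice of $z_i\in\{u_i,v_i\}$. Then $C:=\bigcap_n\cco(A_n)$ is non-empty, and every slice $S$ of $C$ satisfies
\begin{equation}\label{eq:big}
\sup_{u,v\in S}p(u-v)\geq\theta\qquad\mbox{and}\qquad\sup_{u\in S}p(u-c)\geq1\quad\mbox{for all }c\in X.
\end{equation}
\end{lemma}

\begin{proof}
We have $\co(A_n)\subseteq\co(A_{n+1})+\gamma_nB_X$. Iterating this inclusion from a point of $A_n$ gives a Cauchy sequence whose limit is in $C$. Thus $C\neq\emptyset$, and every point of $A_n$ is within $\delta_n:=\sum_{l\geq n}\gamma_l$ of a point of $C$.

Let $S=\{x\in C:f(x)>\alpha\}$ with $\Vert f\Vert\leq1$. Fix $c\in X$ and $\alpha<\alpha'<\sup f(C)$. For each $n$ there is $y\in A_n$ with $f(y)>\alpha'$. Apply the hypothesis, and let $z_i$ be whichever of $u_i,v_i$ gives the smaller value of $f$. It follows that, for some $i$, both $f(u_i)$ and $f(v_i)$ exceed $\alpha'-\gamma_n$. Take $u,v\in C$ within $\delta_{n+1}$ of $u_i$ and $v_i$ respectively. For large $n$ they belong to $S$, and letting $n\to\infty$ gives \eqref{eq:big}.
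\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem \ref{theo:rnp}]
By Theorem \ref{theo:cpcp} we may assume that $X$ has the CPCP, and hence that it is strongly regular. Take $e\in X$ with $\Vert e\Vert=6$, and let $(x_j)$ and $p$ be given by Proposition \ref{prop:bush}. Choose $L>0$ with $p\leq L\Vert\cdot\Vert$. We apply Lemma \ref{lemma:limit} twice.

First, Proposition \ref{prop:bush}(2) with $y=x_j$ shows that the sets $\{x_j:j\geq n\}$ satisfy the hypothesis of Lemma \ref{lemma:limit} with $\gamma_n=\eps_n$. So
$$Q:=\bigcap_n\cco\{x_j:j\geq n\}\subseteq B_X$$
is non-empty and its slices satisfy \eqref{eq:big}. Moreover, $p\leq1$ on $Q$ and $p\leq\theta$ on $Q-Q$.

Second, consider the decreasing sets
$$A_n:=\{y\in X:p(y)\leq1\mbox{ and }\Vert y-x_j\Vert\leq3\mbox{ for some }j\geq n\}.$$
Let $y\in A_n$, take a corresponding $j\geq n$, and let $c\in X$. In the notation of Proposition \ref{prop:bush}(2), put $\tilde y_l:=y_l/(1+2\eps_j)$ for $l\in\{s_i,t_i\}$. Then $p(\tilde y_l)\leq1$ and
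$$\Vert\tilde y_l-x_l\Vert=\frac{\Vert y-x_j-2\eps_jx_l\Vert}{1+2\eps_j}\leq3,$$
so $\tilde y_l\in A_{n+1}$. Also $\Vert y_l\Vert\leq4$, so $\Vert\tilde y_l-y_l\Vert\leq8\eps_j$. Hence the hypothesis of Lemma \ref{lemma:limit} holds with $u_i=\tilde y_{s_i}$, $v_i=\tilde y_{t_i}$ and $\gamma_n=(9+16L)\eps_n$. Therefore the slices of $C:=\bigcap_n\cco(A_n)$ satisfy \eqref{eq:big}. By the definition of $A_n$,
\begin{equation}\label{eq:sandwich}
\{p\leq1\}\cap2B_X\subseteq C\subseteq\{p\leq1\}\cap4B_X.
\end{equation}

Now define
$$B:=\cco\big(C\cup-C\cup(e+\rho Q)\cup-(e+\rho Q)\big).$$
By \eqref{eq:sandwich}, $B$ is the unit ball of an equivalent norm $\vert\cdot\vert$, and it contains $Q$ and $\frac1\theta(Q-Q)$. Lemma \ref{lemma:upper} gives $r(X,\vert\cdot\vert)\leq\rho$ and $d(X,\vert\cdot\vert)\leq\theta\rho$.

For the reverse inequalities we may assume that $\rho>0$. Since $p(e)=0$, we have $p\leq1$ on $B$, that is, $p\leq\vert\cdot\vert$. A slice of $B$ meets one of the four sets which generate $B$. So, up to a change of sign, it contains a slice of $C$ or a set $e+\rho S$ with $S$ a slice of $Q$. By \eqref{eq:big}, in the first case it has radius at least $1$ and diameter at least $\theta$. In the second case it has radius at least $\rho$ and diameter at least $\theta\rho$. Thus $r(X,\vert\cdot\vert)=\rho$ and $d(X,\vert\cdot\vert)=\theta\rho$.

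Taking $\rho=1$ and $\theta\in\{1,2\}$ shows that (1) implies (2) and (3). The converse implications hold because $d(X)=0$ for every equivalent norm on a space with the RNP.
\end{proof}

We finish with the examples mentioned in the introduction. Recall that $X$ has the \textit{point of continuity property (PCP)} if every non-empty closed bounded subset of $X$ has non-empty relatively weakly open subsets of arbitrarily small diameter.

\begin{corollary}\label{coro:examples}
\begin{enumerate}
\item For every $\theta\in[1,2]$ there is a Banach space with the PCP such that $r(X)=1$ and $d(X)=\theta$. In particular, there is a Banach space with the PCP and the slice-D2P.
\item There is a strongly regular Banach space with the D2P.
\end{enumerate}
\end{corollary}

\begin{proof}
There are spaces with the PCP which fail the RNP \cite{br}, and strongly regular spaces which fail the CPCP \cite[Theorem VI.1]{gms}. These properties are invariant under renorming, so Theorems \ref{theo:rnp} and \ref{theo:cpcp} apply.
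\end{proof}

\begin{remark}
Part (1) answers the question raised after \cite[Corollary 2.6]{blr1} and its variant for the CPCP in \cite[Remark 3.4]{rz}; in \cite{rz} spaces with the CPCP and $d(X)\geq2-\eps$ were obtained. Part (2) answers \cite[Question 3]{lr}, which asked only for the r-BWOP; in \cite{lr} strongly regular spaces were constructed in which all non-empty relatively weakly open subsets of the ball have diameter at least $2-\eps$.
\end{remark}

\end{document}
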